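\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{tikz}
\usepackage[colorlinks=true,linkcolor=black,citecolor=green!50!black]{hyperref}

\newcommand{\eqdef}{\stackrel{\text{def}}=}
\DeclareMathOperator{\conv}{conv}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\title[Two-point modules and empty monochromatic triangles]{Two-point modules,\\ and the number of empty monochromatic triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that every set of $n$ red and blue points in general
  position in the plane spans $\Omega(n^2)$ empty monochromatic
  triangles. This order of magnitude is optimal and settles a
  conjecture of Aichholzer, Fabila-Monroy, Flores-Pe\~naloza, Hackl,
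  Huemer and Urrutia. The previous bound, due to Pach and T\'oth, was
  $\Omega(n^{4/3})$. The proof can be phrased in terms of the \emph{modules} of Bouvel,
  F\'eray, Goaoc and Koechlin: a shortage of empty monochromatic
  triangles creates many modules made of one red and one blue point,
  and such a module can stand for a point of either color.
\end{abstract}

\maketitle

\section{Introduction}

A triangle spanned by a planar point set $P$ is {\em empty} if its
interior contains no point of $P$. The smallest number of empty
triangles spanned by $n$ points in general position has been known to
be $\Theta(n^2)$ since the 1980s~\cite{BF,KM}. Suppose now that each
point is colored red or blue, and that we count only the {\em
  monochromatic} empty triangles, whose three vertices have the same
color. Each color class then obstructs the triangles of the other one.
Aichholzer et al.~\cite{AFFHHU} conjectured that quadratically many
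triangles always survive.

\medskip

We prove this conjecture, and phrase the proof in terms of the {\em modules} that
Bouvel, F\'eray, Goaoc and Koechlin~\cite{BFGK} introduced to decompose
order types. Their guiding idea is that a group of points which the
other points cannot tell apart may be handled as a single proxy point.
Something similar holds for groups made of one red and one blue point, whose proxy
can be given whichever color is needed.

\medskip

Our contributions are as follows.
\begin{itemize}
\item We show that in every large two-colored point set, a positive
  proportion of all pairs of points are sides of empty monochromatic
  triangles. This implies the conjecture.
\item As a tool, we bound the number of empty wedges between the two
  sides of a line, for uncolored point sets with no large subset in
  convex position.
\end{itemize}

\medskip

All point sets below are finite subsets of the plane with no three
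points on a line. After a rotation, we also assume that their points
have distinct abscissas. A {\em pair} is a set of two points, which we
identify with the segment joining them, and $\ell(e)$ is the line
through the pair~$e$. The words {\em above} and {\em below} are meant
strictly. A line {\em splits} a set if that set has points on both
sides of it.

\subsection{Context and motivation}

We begin with the history of the problem and with the notion in which
our proof is phrased.

\subsubsection*{Holes.}

A {\em $k$-hole} of $P$ is a set of $k$ points of $P$ in convex
position whose convex hull contains no other point of $P$. Any $10$
points span a $5$-hole~\cite{Harborth}, whereas Horton~\cite{Horton}
built arbitrarily large sets with no $7$-hole. The minimum number of
$3$-holes among $n$ points is at least $n^2-O(n\log n)$~\cite{BF} and,
for large $n$, less than $1.62\,n^2$~\cite{BV}.

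\subsubsection*{Colored point sets.}

Colored versions of these questions were studied by Devillers, Hurtado,
K\'arolyi and Seara~\cite{DHKS}. They showed that with three colors
there may be no empty monochromatic triangle at all, while with two
colors there are always $\Omega(n)$. Aichholzer et al.~\cite{AFFHHU}
raised the latter bound to $\Omega(n^{5/4})$, and Pach and
T\'oth~\cite{PT} to $\Omega(n^{4/3})$. To our knowledge, this had not
been improved since. Recent work has instead allowed the triangles to
contain a bounded number of points~\cite{BDIMPS,BDIMS}.

\subsubsection*{Modules.}

Following~\cite{BFGK}, a partition of a point set into two parts is a
{\em modular bipartition} if no line through two points of one part
splits the other part. The parts are then called {\em modules}. They
are mutually avoiding in the sense of Aronov et al.~\cite{AEGKKPS}. All
points of one module see the other module in the same order, and the
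crossings among the segments joining the two modules can be read from
these two orders~\cite[Section~7]{BFGK}.

\subsection{Our results}

We state the main theorem, and then the two estimates from which it
follows.

\subsubsection*{Empty monochromatic triangles.}

Call a pair of points of a two-colored set {\em active} if it is a side
of an empty monochromatic triangle.

\begin{theorem}\label{thm:main}
  There is a constant $c>0$ such that every two-colored set of
  $n \ge 10$ points has at least $cn^2$ active pairs, and therefore at
  least $cn^2/3$ empty monochromatic triangles.
\end{theorem}

\noindent
Since some sets have only $O(n^2)$ empty triangles altogether, the
minimum number of empty monochromatic triangles is $\Theta(n^2)$.

\subsubsection*{Facing pairs.}

Let $e$ and $f$ be disjoint pairs of $P$ that form a modular
bipartition of $e \cup f$. This means that they are opposite sides of a
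convex quadrilateral. Write $H(e,f)$ for the open half-plane that is
bounded by $\ell(e)$ and contains $f$. We say that $(e,f)$ is a {\em
  facing pair} if the wedge $H(e,f) \cap H(f,e)$ contains no point of
$P$; see Figure~\ref{fig:facing}.

For $1 \le m < n$, let $A$ be the set of the $m$ leftmost points of $P$
and let $R \eqdef P \setminus A$. We denote by $\Phi_m(P)$ the number of
facing pairs $(e,f)$ with $e \subseteq A$ and $f \subseteq R$.

\begin{figure}[ht]
  \centering
  \begin{tikzpicture}[scale=1.1]
    \fill[black!10] (-.5,-.025)--(4.5,.225)--(4.5,1.15)--(-.5,.65)--cycle;
    \draw[dashed] (-.5,-.025)--(4.5,.225);
    \draw[dashed] (-.5,.65)--(4.5,1.15);
    \draw[very thick] (0,0)--(.8,.04) node[midway,below] {$e$};
    \draw[very thick] (3.2,1.02)--(4,1.1) node[midway,above] {$f$};
    \fill (0,0) circle (2pt) (.8,.04) circle (2pt)
          (3.2,1.02) circle (2pt) (4,1.1) circle (2pt);
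    \begin{scope}[xshift=8cm,yshift=-.3cm]
      \fill[black!10] (-1.8,1.8)--(0,0)--(1.8,1.8)--cycle;
      \draw[dashed] (-1.8,1.8)--(0,0)--(1.8,1.8);
      \draw[very thick] (-1.4,1.4)--(-.8,.8) node[midway,below left] {$e$};
      \draw[very thick] (1.4,1.4)--(.8,.8) node[midway,below right] {$f$};
      \fill (-1.4,1.4) circle (2pt) (-.8,.8) circle (2pt)
            (1.4,1.4) circle (2pt) (.8,.8) circle (2pt);
    \end{scope}
  \end{tikzpicture}
  \caption{Two facing pairs, called a corridor (left) and a funnel
    (right) in Section~\ref{sec:upper}. The shaded wedges contain no
    point of $P$.}
  \label{fig:facing}
\end{figure}

\subsubsection*{A lower bound on the number of facing pairs.}

Our first estimate shows that if active pairs are scarce and $m$ is a
small fraction of $n$, then there are nearly $mn/2$ facing pairs.

\begin{proposition}\label{prop:lower}
  There is a constant $C_0$ with the following property. Let $P$ be a
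  two-colored set of $n$ points with $g$ active pairs, and put
  $D \eqdef \sqrt{2g}+2$. For $1 \le m \le n-4$,
  \[ \Phi_m(P) \ \ge\ \tfrac12 (n-m)(m-3D-11) - 10g - 2C_0m^2. \]
\end{proposition}

\subsubsection*{An upper bound on the number of facing pairs.}

Our second estimate does not involve colors. Let $h(P)$ be the largest
size of a subset of $P$ in convex position.

\begin{proposition}\label{prop:upper}
  Let $P$ be a set of $n$ points, let $1 \le m<n$, and let $k \ge 0$ be
  an integer with $4^k \le n$. Then
  \[ \Phi_m(P) \ \le\ 25 \left(\tfrac34\right)^{k/2} mn + 4^{k+1} m\,\big(m+h(P)\big). \]
\end{proposition}

\noindent
The term $h(P)$ is needed: two flat convex chains bulging towards each
other have $(m-1)(n-m-1)$ facing pairs. We shall see, however, that
$g=o(n^2)$ forces $h(P)=o(n)$. The two propositions then contradict
each other when $k$ is a large constant and $m/n$ is a sufficiently
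small constant.

\subsection{Discussion and related work}

\subsubsection*{The role of modules.}

Almost all realizable chirotopes are indecomposable~\cite{BFGK}, so one
cannot hope to decompose $P$ itself. Modules of subsets of $P$ appear
in two ways. For Proposition~\ref{prop:lower}, the modules are exact:
one is a pair, and the other consists of the apexes of the empty
triangles on one side of that pair. For Proposition~\ref{prop:upper},
they are approximate: one set is split by few of the lines spanned by
the other. This relaxation comes from the work of Pach, Rubin and
Tardos~\cite{PRT} on crossing families; see also
Gehrunger~\cite{Gehrunger}.

\subsubsection*{Discrepancy.}

Like those of~\cite{AFFHHU,PT}, our proof starts from the fact that a
convex region in which one color outnumbers the other contains many
empty monochromatic triangles. Lemma~\ref{lem:discrepancy} is their
argument, rewritten for active pairs. The new part of the proof is the
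treatment of colorings that are balanced in every convex region.

\subsubsection*{Empty wedges and $5$-holes.}

Facing pairs are the empty wedges of Pinchasi, Radoi\v{c}i\'c and
Sharir~\cite{PRS}, who related their number to the numbers of holes and
proved that it is $O(n^2)$. The observation that a $4$-hole with a
nonempty wedge extends to a $5$-hole is standard; see~\cite{PRS,ABHKPSVV}.
Lower bounds on the number of $5$-holes are given
in~\cite{ABHKPSVV,AS,Nicolas}. Every $5$-hole contains an empty
monochromatic triangle, but one triangle can lie in many $5$-holes, so
such bounds do not transfer directly to our problem.

\subsubsection*{External results.}

Besides Euler's formula, we use the ham-sandwich theorem, through
Willard's partition~\cite{Willard}, and one consequence of the zone
theorem. Harborth's theorem~\cite{Harborth} serves only for small values
of $n$.

\subsection{Perspectives}

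Three questions remain open after this work.

\begin{enumerate}
\item The constant $c$ that our proof yields is effective but very
  small. What is its true value?
\item Devillers et al.~\cite{DHKS} conjectured that every large
  two-colored set has a monochromatic $4$-hole. Our way of producing
  modules needs empty monochromatic triangles to be scarce, so it does
  not apply to that problem.
\item For $d\ge3$, two-colored sets in general position in
  $\mathbb R^d$ span $\Omega(n^{d-2/3})$ empty monochromatic
  simplices~\cite{AFHHU}. Is the right order $n^d$? Projecting from
  $d-2$ points of one color is not enough, because
  Theorem~\ref{thm:main} does not let us choose the color of the
  triangles.
\end{enumerate}

\subsection{Outline of the paper}

\begin{itemize}
\item Sections~\ref{sec:prelim} and~\ref{sec:modules} gather what we
  need on balanced colorings and on two-point modules.
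\item Section~\ref{sec:lower} proves Proposition~\ref{prop:lower}.
\item Section~\ref{sec:upper}, which can be read independently, proves
  Proposition~\ref{prop:upper}.
\item Section~\ref{sec:end} derives Theorem~\ref{thm:main}.
\end{itemize}

\section{Preliminary: some consequences of having few active pairs}
\label{sec:prelim}

In Sections~\ref{sec:prelim} to~\ref{sec:lower}, $P$ is a two-colored
set of $n$ points with $g$ active pairs, and $D=\sqrt{2g}+2$. We write
$g(p)$ for the number of active pairs containing $p$, so that
$\sum_{p\in P} g(p)=2g$.

A subset $I$ of $P$ is an {\em island} if $P \cap \conv(I)=I$. The sets
$P$ and $R$ are islands, and deleting some extreme points from an island
leaves an island.

Let $p\in P$ and let $S \subseteq P\setminus\{p\}$ have at least two
points. The rays from $p$ through the points of $S$ cut the plane into
$|S|$ {\em sectors}, each of which has two {\em ends} in $S$. With at
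most one exception, the sectors have angle less than $\pi$, and we call
those sectors {\em convex}. A convex sector defines a triangle, formed
by $p$ and its two ends, whose interior contains no point of $S$.
Distinct sectors have distinct first ends in counterclockwise order.
Hence
\begin{equation}\label{eq:fan}
  \text{at most $g(p)$ convex sectors define an empty monochromatic triangle.}
\end{equation}

\begin{lemma}\label{lem:discrepancy}
  In every island, the numbers of red and blue points differ by at most
  $D$. Moreover, $h(P) \le 4D$.
\end{lemma}
\begin{proof}
  Let $I$ be an island with $r$ red and $b$ blue points. By symmetry,
  and since $D\ge2$, we may assume that $r-b \ge 3$. Around a red point
  $p \in I$, the other red points of $I$ form at least $r-2$ convex
  sectors. The triangles that they define lie in $\conv(I)$, have
  disjoint interiors, and have no red point inside. At least $r-2-b$ of
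  them are therefore empty, and~\eqref{eq:fan} gives $g(p) \ge r-b-2$.
  Summing over $p$, we get $2g \ge r(r-b-2) \ge (r-b-2)^2$, that is,
  $r-b \le D$.

  Now let $C \subseteq P$ be in convex position. The set
  $P \cap \conv(C)$ is an island, and it remains one after deleting the
  red points of $C$. Applying the first assertion to both islands shows
  that $C$ has at most $2D$ red points. The same holds for blue points.
\end{proof}

The next lemma says that colors nearly alternate around a point that
lies in few active pairs.

\begin{lemma}\label{lem:alternation}
  Let $I$ be an island with $|I| \ge 4$ and let $p \in I$. Among the
  sectors of $I \setminus \{p\}$ around $p$, at most
  $\mu(p) \eqdef 2g(p)+D+3$ have two ends of the same color.
\end{lemma}
\begin{proof}
  Say that $p$ is red. Let $\rho$ count the sectors with two red ends,
  and $\beta$ those with two blue ends. As $I$ is an island, every
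  convex sector defines an empty triangle, so $\rho \le g(p)+1$
  by~\eqref{eq:fan}. Each point of $I\setminus\{p\}$ is an end of two
  sectors, so $\beta-\rho$ equals the number of blue points minus the
  number of red points in $I \setminus \{p\}$. By
  Lemma~\ref{lem:discrepancy}, $\beta-\rho \le D+1$, and thus
  $\rho+\beta \le 2g(p)+D+3$.
\end{proof}

\section{Two-point modules}
\label{sec:modules}

We now show that every pair is a module of a natural subset of $P$, and
explain what is gained when its two points have different colors. Such
a pair is called {\em bichromatic}.

\subsection{The apexes of a pair}

Let $e=\{a,a'\}$ be a pair of $P$ and let $H$ be an open half-plane
bounded by $\ell(e)$. We denote by $M(e,H)$ the set of points
$p \in P \cap H$ such that the triangle $aa'p$ is empty. For $p\in H$,
let $\alpha(p)$ and $\alpha'(p)$ be the angles of the triangle $aa'p$ at
$a$ and at~$a'$.

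\begin{lemma}\label{lem:module}
  Sorting $M(e,H)$ by increasing $\alpha$ sorts it by decreasing
  $\alpha'$, and $e$ is a module of $e \cup M(e,H)$. If $f$ consists of
  two consecutive points of $M(e,H)$ in this order, then $e \cup f$ is a
  $4$-hole with opposite sides $e$ and $f$.
\end{lemma}
\begin{proof}
  A point $u \in H$ is interior to the triangle $aa'p$ if and only if
  $\alpha(u)<\alpha(p)$ and $\alpha'(u)<\alpha'(p)$. So $M(e,H)$ is the
  set of minimal elements of $P \cap H$ for the product order on
  $(\alpha,\alpha')$. This proves the claim on the two orders.

  Take $p,p' \in M(e,H)$ with $\alpha(p)<\alpha(p')$, and hence
  $\alpha'(p')<\alpha'(p)$. The ray from $a$ through $p$ meets the
  segment $a'p'$, and the ray from $a'$ through $p'$ meets the segment
  $ap$. These two segments therefore cross, so $aa'pp'$ is a convex
  quadrilateral. In particular the line $pp'$ does not split $e$. Since
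  $\ell(e)$ does not split $M(e,H)$ either, $e$ is a module.

  Finally, suppose that a point $u\in P$ is interior to this
  quadrilateral. Then $\alpha(u)<\alpha(p')$ and
  $\alpha'(u)<\alpha'(p)$. Some minimal element $v \in M(e,H)$ is at
  most $u$ in the product order, and so satisfies the same two
  inequalities. Thus $v$ comes after $p$ and before $p'$, and these two
  points are not consecutive.
\end{proof}

\subsection{A proxy with both colors}

\begin{lemma}\label{lem:extension}
  Let $e$ and $f$ be opposite sides of a $4$-hole, with $e$ bichromatic.
  If no active pair joins a point of $e$ to a point of $f$, then $(e,f)$
  is a facing pair.
\end{lemma}
\begin{proof}
  If the two points of $f$ had the same color, they would form an empty
  monochromatic triangle with one of the points of $e$. So $f$ is
  bichromatic too.

  Let $a,a',p,p'$ be the vertices of the hole in cyclic order, with
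  $e=\{a,a'\}$ and $f=\{p,p'\}$. Suppose that $H(e,f) \cap H(f,e)$
  contains a point of $P$. That point is outside the hole, so one of the
  lines $a'p$ and $p'a$, say $a'p$, separates it from the hole. Let $W$
  be the part of $H(e,f) \cap H(f,e)$ lying strictly beyond the line
  $a'p$, and let $z$ be a point of $P \cap W$ closest to that line.

  The interior of the triangle $a'zp$ lies in $W$, so this triangle is
  empty. Gluing it to the hole gives a pentagon $aa'zpp'$. Its angles at
  $a'$ and $p$ are less than $\pi$, because $z$ lies in $H(e,f)$ and in
  $H(f,e)$. The pentagon is thus a $5$-hole. Each of $e$ and $f$ has a
  point of the color of $z$, and these two points form an empty
  monochromatic triangle with $z$. They are an active pair, a
  contradiction.
\end{proof}

\section{Few active pairs force many facing pairs}
\label{sec:lower}

In this section we fix $1\le m \le n-4$ and prove
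Proposition~\ref{prop:lower}. We need many $4$-holes to which
Lemma~\ref{lem:extension} applies, chosen so that each active pair
spoils only a few of them.

\subsection{Viewers}

For $p \in R$ and $a \in A$, let $U(p,a)$ be the set of points of $A$
above the line $pa$. As $A$ lies to the left of $p$, its points are
linearly ordered by their direction from $p$. Two points are consecutive
in this order exactly when they can be named $a$ and $a'$ so that
\begin{equation}\label{eq:consecutive}
  U(p,a)=U(p,a') \cup \{a'\}.
\end{equation}

\begin{definition}
  A point $p \in R$ is a \emph{viewer} of a bichromatic pair
  $\{a,a'\} \subseteq A$ if $a$ and $a'$ are consecutive in the order of
  $A$ around $p$, and the triangle $aa'p$ is empty.
\end{definition}

Colors nearly alternate around $p$ both in $R$ and in $P$. The points of
$A$ can therefore rarely be inserted one at a time among those of $R$,
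which gives the following.

\begin{lemma}\label{lem:viewers}
  Every $p \in R$ is a viewer of at least $\frac12(m-3D-11)-3g(p)$
  pairs.
\end{lemma}
\begin{proof}
  Consider the two neighbors of each point $a \in A$ in the cyclic order
  of $P \setminus \{p\}$ around $p$. By Lemma~\ref{lem:alternation} for
  the island $P$, at most $2\mu(p)$ points $a$ have a neighbor of their
  own color. For every other $a$, the two neighbors share the opposite
  color. If they both lie in $R$, then they are the ends of a sector of
  $R \setminus \{p\}$ in which $a$ is the only point of $A$. By
  Lemma~\ref{lem:alternation} for the island $R$, this happens for at
  most $\mu(p)$ points $a$.

  So at least $m-3\mu(p)$ points of $A$ have a neighbor that lies in $A$
  and has the opposite color. Hence at least $\frac12(m-3\mu(p))-1$
  convex sectors of $P \setminus \{p\}$ have a bichromatic pair of $A$
  as their ends, and $p$ is a viewer of each of these pairs. It remains
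  to substitute the value of $\mu(p)$.
\end{proof}

\subsection{Viewers come in intervals}

Let $p$ be a viewer of $e=\{a,a'\}$, where the points are named as
in~\eqref{eq:consecutive}. The {\em type} of $(e,p)$ is the tuple
$(a,a',U,H)$, where $U=U(p,a)$ and $H$ is the side of $\ell(e)$ that
contains $p$. Note that $p \in M(e,H)$, and that the type also
determines $U(p,a')=U\setminus\{a'\}$.

\begin{lemma}\label{lem:interval}
  The viewers of a given type $(a,a',U,H)$ form an interval of the
  ordered set $M(\{a,a'\},H)$.
\end{lemma}
\begin{proof}
  Let $p$ and $p'$ be viewers of this type, and let $v$ lie between them
  in $M(\{a,a'\},H)$. By Lemma~\ref{lem:module}, each of the angles
  $\alpha(v)$ and $\alpha'(v)$ lies between the corresponding angles of
  $p$ and $p'$. In particular, the vector $v-a$ is a positive
  combination of $p-a$ and $p'-a$. As both of these point to the right,
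  the slope of the line $av$ lies strictly between those of $ap$ and
  $ap'$.

  Thus $v$ is above exactly one of the lines $ap$ and $ap'$. Since
  $U(p,a)=U(p',a)$, we have $v \notin A$, that is, $v\in R$. Moreover,
  at every abscissa the line $av$ runs between the lines $ap$ and $ap'$,
  so $U(v,a)=U$. The same argument at $a'$ gives
  $U(v,a')=U \setminus \{a'\}$. The triangle $aa'v$ being empty, $v$ is
  a viewer of the given type.
\end{proof}

To count the types, we use a classical consequence of the zone
theorem~\cite{CGL,EOS}; see also~\cite{AMS}. There is a constant $C_0$
such that every arrangement of $m\ge1$ lines in the plane satisfies
\begin{equation}\label{eq:zone}
  \sum_F |F|^2 \le C_0\, m^2,
\end{equation}
where $F$ ranges over the two-dimensional faces and $|F|$ is the number
of edges of $F$.

\begin{lemma}\label{lem:types}
  At most $2C_0m^2$ types occur.
\end{lemma}
\begin{proof}
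  Represent the line $y=sx+t$ by the point $(s,t)$. The nonvertical
  lines through a point $a$ then form a line $a^*$. The nonvertical
  lines that avoid $A$ and have exactly the subset $U$ of $A$ above them
  form, if there are any, a face $F_U$ of the arrangement
  $\{a^* \colon a \in A\}$. This face determines~$U$.

  Let $p$ be a viewer of type $(a,a',U,H)$. Each of the lines $pa$ and
  $pa'$ contains a single point of~$A$. Raising the first one slightly,
  or lowering the second one slightly, gives a line in $F_U$. So both
  $a^*$ and $(a')^*$ support an edge of $F_U$. By~\eqref{eq:zone} there
  are at most $C_0m^2$ possible triples $(a,a',U)$, and each leaves two
  choices for $H$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}

Let $\mathcal Q$ be the set of all $(e,f)$ such that $e \subseteq A$ is
a bichromatic pair and $f$ consists of two viewers of $e$ that are
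consecutive in $M(e,H)$, for one of the two sides $H$ of $\ell(e)$. By
Lemma~\ref{lem:interval}, a type with $t$ viewers provides $t-1$
elements of $\mathcal Q$, and different types provide different
elements. Summing the bound of Lemma~\ref{lem:viewers} over $p \in R$
and subtracting the number of types, we obtain
\[ |\mathcal Q| \ \ge\ \tfrac12(n-m)(m-3D-11)-6g-2C_0m^2. \]

Given $a \in A$ and $p \in R$, at most four elements $(e,f)$ of
$\mathcal Q$ satisfy $a \in e$ and $p \in f$. Indeed, the second point
of $e$ is a neighbor of $a$ in the order of $A$ around $p$. Once $e$ is
chosen, $H$ is the side of $\ell(e)$ containing $p$, and the second
point of $f$ is a neighbor of $p$ in $M(e,H)$.

Consequently, for all but at most $4g$ elements $(e,f)$ of $\mathcal Q$,
no active pair joins $e$ to $f$. By Lemmas~\ref{lem:module}
and~\ref{lem:extension}, these elements are facing pairs, and they have
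$e \subseteq A$ and $f \subseteq R$. Hence
$\Phi_m(P) \ge |\mathcal Q|-4g$, which is the announced bound. \qed

\section{Bounding the number of facing pairs}
\label{sec:upper}

Colors play no role in this section. A {\em hull edge} of a set $S$ is a
pair of $S$ whose line does not split $S$. A subset $S$ of $P$ has at
most $\min(|S|,h(P))$ hull edges. The definition of a facing pair
$(e,f)$ gives
\begin{equation}\label{eq:hull}
  \text{$f$ is a hull edge of $P \cap H(e,f)$,} \qquad
  \text{$e$ is a hull edge of $P \cap H(f,e)$.}
\end{equation}

Suppose that both points of $e$ are to the left of both points of $f$.
We call the facing pair $(e,f)$ a {\em funnel} if $f$ is above $\ell(e)$
and $e$ is above $\ell(f)$, or if both are below. Otherwise we call it a
{\em corridor}; see Figure~\ref{fig:facing}. Funnels are easy to count,
and most of the work concerns corridors.

\subsection{Three auxiliary lemmas}

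\begin{lemma}\label{lem:nested}
  Let $S_1 \subseteq S_2 \subseteq \dots \subseteq S_t$ be subsets of
  $P$. No two of the hull edges of these sets cross.
\end{lemma}
\begin{proof}
  For $i \le j$, the line through a hull edge of $S_j$ does not split
  $S_i$.
\end{proof}

The second lemma is purely combinatorial. Consider a bipartite graph
with vertex classes $X$ and $Y$ and no isolated vertex, in which every
vertex ranks its neighbors $1,2,3,\ldots$ in some order. For a vertex
$v$, let $\lambda(v)$ be the largest rank that $v$ {\em receives} from
one of its neighbors.

\begin{lemma}\label{lem:ranks}
  Such a graph has at most
  $2\big(\sum_{u \in X}\lambda(u)\big)^{1/2}\big(\sum_{v \in Y}\lambda(v)\big)^{1/2}$
  edges.
\end{lemma}
\begin{proof}
  Fix $t>0$. For an edge $uv$ with $u \in X$ and $v \in Y$, let $i$ be
  the rank that $u$ gives to $v$, and $j$ the rank that $v$ gives to
  $u$. If $j \le ti$, then $j \le t\lambda(v)$, and at most
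  $t\lambda(v)$ edges at $v$ have this property. Otherwise
  $i<\lambda(u)/t$, and at most $\lambda(u)/t$ edges at $u$ have this
  property. So the number of edges is at most
  $t\sum_{v\in Y} \lambda(v)+t^{-1}\sum_{u\in X} \lambda(u)$, and we
  optimize over $t$.
\end{proof}

The third lemma is Willard's partition~\cite{Willard}, whose proof we
recall.

\begin{lemma}\label{lem:willard}
  For every $k\ge0$, the set $R$ can be partitioned into at most $4^k$
  parts of size at most $\lceil |R|/4^k \rceil$ so that every line
  splits at most $3^k$ parts. Moreover, there is a set $\mathcal L$ of
  at most $4^k$ lines avoiding $P$ such that any two parts are separated
  by a line of $\mathcal L$.
\end{lemma}
\begin{proof}
  Given $S\subseteq R$, halve it by a line, and halve both halves by a
  second line using the ham-sandwich theorem. After a small
  perturbation, the two lines avoid $P$ and cut $S$ into four subsets of
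  size at most $\lceil |S|/4 \rceil$. Any line meets at most three of
  the four open regions. Start from $R$ and repeat this construction to
  depth $k$. It uses at most $2(4^k-1)/3$ lines, and a line that does
  not split a set splits none of its subsets.
\end{proof}

\subsection{Corridors and approximate modules}

For $B \subseteq R$, let $\iota(B)$ be the number of pairs of $A$ whose
line splits $B$. It vanishes if $B$ is a module of $A \cup B$. The
following lemma is the main step of this section.

\begin{lemma}\label{lem:corridors}
  There are at most $17\,|B|\sqrt{\iota(B)}$ corridors $(e,f)$ such that
  $e \subseteq A$, $f \subseteq B$ and $\ell(e)$ splits $B$.
\end{lemma}
\begin{proof}
  We first count those in which $f$ is above $\ell(e)$ and $e$ is below
  $\ell(f)$. We view them as the edges of a bipartite graph, whose
  vertices are the pairs $e$ and $f$ that occur in them.

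  If $f$ is a neighbor of $e$, then every point of $B$ above $\ell(e)$
  is on or above $\ell(f)$. The neighbors of $e$ are thus edges of the
  lower convex hull of one and the same set, and we let $e$ rank them
  {\em from right to left}. Likewise, the neighbors of $f$ are edges of
  the upper convex hull of the points of $A$ below $\ell(f)$, and we let
  $f$ rank them {\em from left to right}. We now bound the two sums of
  Lemma~\ref{lem:ranks}.

  \medskip

  \noindent{\it Step 1: we have $\sum_f \lambda(f) \le 3|B|^2$.}
  For $p \in B$ and a nonvertical line $L$ through $p$, let $B_{p,L}$
  consist of $p$ and of the points of $B$ that are to the left of $p$
  and on or above $L$. For fixed $p$, these sets are nested. By
  Lemma~\ref{lem:nested}, their hull edges form a plane graph
  $\Gamma_p$, which has at most $3|B|$ edges. It is therefore enough to
  show that each $f$ belongs to at least $\lambda(f)$ of the
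  graphs~$\Gamma_p$.

  Let $e$ give the rank $\lambda(f)$ to $f$. Let $f'$ be any of the
  $\lambda(f)$ neighbors of $e$ that are equal to $f$ or to its right,
  and let $p$ be the right endpoint of $f'$. Distinct choices of $f'$
  give distinct points~$p$. We claim that $f \in \Gamma_p$.

  Let $L$ be the line through $p$ and an endpoint $q$ of $e$. As $p$ is
  above $\ell(e)$, the line $L$ is above $\ell(e)$ to the right of $q$.
  So $B_{p,L}$ lies above $\ell(e)$, and hence on or above $\ell(f)$. As
  $q$ is below $\ell(f')$, the line $L$ is below $\ell(f')$ to the left
  of $p$. The points of $f$ are on or above $\ell(f')$ and not to the
  right of $p$, so they belong to $B_{p,L}$. Altogether, $f$ is a hull
  edge of $B_{p,L}$, as claimed.

  \medskip

  \noindent{\it Step 2: we have $\sum_e \lambda(e) \le 6\,\iota(B)$.}
  A half-turn of the plane exchanges left with right and above with
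  below. So the argument of Step~1 also applies to $A$, and gives a
  plane graph $\Gamma_q$ on $A$ for each $q \in A$, with the following
  property. If $e$ and $e'$ are neighbors of the same pair $f$, if $e'$
  is equal to $e$ or to its left, and if $q$ is the left endpoint of
  $e'$, then $e \in \Gamma_q$.

  In this situation, let $v \neq q$ be an endpoint of $e$, so that $v$
  is to the right of $q$. We claim that the line $qv$ splits $B$. Since
  $v$ is on or below $\ell(e')$, the line $qv$ is on or below $\ell(e')$
  to the right of $q$. The points of $f$ are thus above it. Since $q$ is
  on or below $\ell(e)$, the line $qv$ is on or above $\ell(e)$ to the
  right of $v$. As $\ell(e)$ splits $B$, some point of $B$ is below the
  line $qv$. This proves the claim.

  Let $N(q)$ be the set of points $v \in A\setminus\{q\}$ such that the
  line $qv$ splits $B$, and let $\Gamma'_q$ be the subgraph of
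  $\Gamma_q$ induced on $\{q\} \cup N(q)$. We have shown that each $e$
  belongs to at least $\lambda(e)$ of the graphs $\Gamma'_q$. Being
  plane, $\Gamma'_q$ has at most $3|N(q)|$ edges, and
  $\sum_{q\in A} |N(q)|=2\iota(B)$. This completes Step~2.

  \medskip

  By Lemma~\ref{lem:ranks}, our bipartite graph has at most
  $2\sqrt{18}\,|B|\sqrt{\iota(B)}$ edges. Reflecting in a horizontal
  line gives the same bound for the remaining corridors, and
  $4\sqrt{18}<17$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:upper}}

Partition $R$ as in Lemma~\ref{lem:willard}. Since $4^k \le n$, each
part has at most $2n/4^k$ points. Every facing pair $(e,f)$ with
$e \subseteq A$ and $f \subseteq R$ falls under at least one of the
following four cases.

\medskip

\noindent{\it Case 1: $(e,f)$ is a funnel.}
Suppose that each pair is above the line of the other, and let $q$ be
the right endpoint of $e$. The lines $\ell(e)$ and $\ell(f)$ cross at an
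abscissa between $e$ and $f$, and to the left of this crossing $\ell(e)$
is above $\ell(f)$. Any point to the left of $q$ and above $\ell(e)$ is
therefore in $H(e,f)\cap H(f,e)$, and so is not in $P$. This determines
$e$ from $q$: among the lines joining $q$ to a point of $P$ on its left,
$\ell(e)$ has the smallest slope. There are thus at most $m$ choices for
$e$, and by~\eqref{eq:hull} at most $h(P)$ choices for $f$ once $e$ is
chosen. Adding the mirror case, we find at most $2m\,h(P)$ funnels.

\medskip

\noindent{\it Case 2: the points of $f$ lie in different parts.}
There are at most $m^2$ choices for $e$ together with the half-plane
$H=H(e,f)$. By~\eqref{eq:hull}, $f$ is a hull edge of $P \cap H$, and it
is crossed by a line of $\mathcal L$. Each such line crosses at most two
hull edges. This case contributes at most $2 \cdot 4^k m^2$ facing
pairs.

\medskip

\noindent{\it Case 3: $f$ lies in a part $B$ that $\ell(e)$ does not split.}
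Then $B \subseteq H(e,f)$, so $f$ is a hull edge of $B$
by~\eqref{eq:hull}. There are at most $4^k h(P)$ choices for $f$, two
choices for $H(f,e)$, and at most $m$ choices for the hull edge $e$ of
$A \cap H(f,e)$. This case contributes at most $2 \cdot 4^k m\,h(P)$
facing pairs.

\medskip

\noindent{\it Case 4: $(e,f)$ is a corridor, and $f$ lies in a part $B$ that $\ell(e)$ splits.}
Every line splits at most $3^k$ parts, so
$\sum_B \iota(B) \le 3^k m^2/2$. By Lemma~\ref{lem:corridors} and the
Cauchy--Schwarz inequality, this case contributes at most
\[ 17 \cdot \frac{2n}{4^k} \sum_B \sqrt{\iota(B)}
   \ \le\ 17 \cdot \frac{2n}{4^k} \sqrt{4^k \cdot \frac{3^k m^2}{2}}
   \ \le\ 25 \left(\tfrac34\right)^{k/2} mn \]
facing pairs.

\medskip

The first three contributions add up to at most $4^{k+1}m(m+h(P))$, and
the proposition follows.~\qed

\section{Concluding the proof of Theorem~\ref{thm:main}}
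\label{sec:end}

Any set of at least $10$ points has a $5$-hole~\cite{Harborth}, three
vertices of which have the same color. Such a set thus has an active
pair. If the theorem were false, there would therefore be a sequence of
two-colored sets $P$ along which $n \to \infty$ and $g=o(n^2)$. Along
this sequence $D=o(n)$, and $h(P)=o(n)$ by Lemma~\ref{lem:discrepancy}.

Take $k=40$, so that $25\,(3/4)^{k/2}<1/10$, and set
\[ \delta \eqdef \frac{1}{10\,(4^{41}+2C_0+1)}, \qquad m \eqdef \lfloor \delta n \rfloor. \]
For $n$ large, Propositions~\ref{prop:lower} and~\ref{prop:upper} both
apply. Dividing them by $mn$ gives
\[ \frac{1-\delta}{2}-2C_0\delta-o(1) \ \le\ \frac{\Phi_m(P)}{mn}
   \ \le\ \frac1{10}+4^{41}\delta+o(1). \]
In the limit, we obtain
$\frac12 \le \frac1{10}+\left(4^{41}+2C_0+\frac12\right)\delta \le \frac15$,
which is absurd. So the number of active pairs is at least $cn^2$ for
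some constant $c>0$. Since each empty monochromatic triangle accounts
for three active pairs, there are at least $cn^2/3$ such triangles. \qed

\end{document}
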